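# Smooth classification of accessible actions of higher rank semisimple Lie groups and their lattices

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least 2. We show that a volume-preserving $C^\infty$ action of $G$, or of a lattice in $G$, on a closed manifold is smoothly conjugate to an algebraic action as soon as one element is partially hyperbolic and accessible. No bunching is assumed, and it suffices that finitely many elements be jointly accessible. In particular, every volume-preserving Anosov action of $G$ is algebraic.

## 1. Introduction

A single hyperbolic diffeomorphism can be deformed in many ways. One expects this freedom to disappear when the diffeomorphism belongs to a volume-preserving action of a higher rank semisimple group or lattice. R. Zimmer's cocycle superrigidity theorem gives an algebraic description of the derivative of such an action, but only in a measurable framing [24]. The examples of A. Katok and J. Lewis show that this framing can be singular [10]. The question is how much hyperbolicity excludes the singularities.

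E. Goetze and R. Spatzier classified the volume-preserving Anosov actions of groups of rank at least three which are trellised and multiplicity free, as well as the volume-preserving Cartan actions of lattices [7]. D. Damjanović, Spatzier, K. Vinhage and D. Xu classified the accessible volume-preserving actions of $G$ for which a dense set of elements of a split Cartan subgroup is partially hyperbolic with one common center bundle [5].

For lattices, A. Brown, F. Rodriguez Hertz and Z. Wang treated Anosov actions on nilmanifolds [4]. H. Lee and A. Maldonado recently classified the volume-preserving Anosov actions of lattices in simple groups on arbitrary closed manifolds [16]. For real analytic lattice actions with an ergodic volume, Rodriguez Hertz and Wang obtain an algebraic model on an open dense set without any hyperbolicity [21].

We will show that one accessible partially hyperbolic element is enough, for groups and lattices alike. Its center bundle may carry nonzero exponents and need not be integrable or bunched.

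*Definition* 1.1. Let $\Lambda$ be a cocompact lattice in a connected, simply connected Lie group $H$. We write $\mathrm{Aff}(H/\Lambda)$ for the group of diffeomorphisms of $H/\Lambda$ which preserve the Lie algebra of right invariant vector fields.

*Definition* 1.2. A diffeomorphism $f$ of a closed manifold $M$ is *partially hyperbolic* if there are a continuous invariant splitting $TM=E\oplus F$ and an $n\geq1$ such that
$$\|df^nv\|\le \tfrac12\min(1,\|df^nw\|)$$
for all unit vectors $v\in E(x)$, $w\in F(x)$. The bundle $E$ is tangent to the *strong stable foliation* $W$. Finitely many such diffeomorphisms $f_1,\dots,f_r$ are *jointly accessible* if any two points are joined by a path made of finitely many arcs, each in a leaf of one of the foliations $W_1,\dots,W_r$.

Throughout, $G$ is a connected semisimple Lie group with finite center, each simple factor of which has real rank at least two, and $D$ is either $G$ or a lattice in $G$. The group $D$ acts by a $C^\infty$ action on a closed connected manifold $M$, preserving a smooth volume $\mu$ of total mass one.

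THEOREM 1.3. *Suppose that $D$ contains finitely many jointly accessible partially hyperbolic elements. Then there exist*

1. *a connected, simply connected Lie group $H$ and a cocompact lattice $\Lambda\subset H$,*
2. *a compact group $K\subset\mathrm{Aff}(H/\Lambda)$ acting freely, whose identity component consists of left translations, and*
3. *a $C^\infty$ diffeomorphism $M\to K\backslash H/\Lambda$*

*under which each element of $D$ is induced by an element of $\mathrm{Aff}(H/\Lambda)$ normalizing $K$. A subgroup of finite index in $D$ lifts to an affine action on $H/\Lambda$ commuting with $K$. If $D=G$, the lifted action is by left translations.*

We call such an action *algebraic*.

COROLLARY 1.4. *The action is algebraic in each of the following cases.*

1. *One element has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ and is accessible in the usual sense.*
2. *The strong stable bundles of finitely many elements span $TM$. This includes the weakly hyperbolic actions of Margulis and Qian* [18].

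As in [7], an action of $G$ is *Anosov* if it is locally faithful, its orbits form a foliation, and some element is uniformly hyperbolic on the normal bundle of that foliation.

COROLLARY 1.5. *Every volume-preserving Anosov action of $G$ is algebraic. If it is trellised, then $K$ can be taken finite.*

Thus the trellis, the multiplicity condition and the restriction to rank three can all be removed from [7, Th. 1.2], provided that double coset spaces are admitted as models. Examples show that these models are needed [5]. We do not treat rank one factors, for which the multiplicity condition of [7] is not defined either.

Accessibility cannot be omitted. Take the product of a Katok–Lewis action with the toral action given by a high symmetric power of the standard representation. It has partially hyperbolic elements. If it were algebraic it would preserve a connection, and so would its first factor, contrary to [2].

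The main difficulty is that nothing is known uniformly about the derivative apart from one dominated splitting for each $f_i$. In Section 2 we show that every continuous invariant section of a smooth vector bundle is nevertheless uniformly smooth along strong stable leaves. We first obtain smoothness, without bounds, on typical Pesin manifolds of other elements. An inequality of Lasota–Yorke type [14] then produces the bounds. In Section 3 we use this to construct an invariant partial connection, prove that its broken geodesics depend smoothly on their parameters, and obtain the homogeneous structure.

Several ideas are borrowed. The algebra generated by stable projections is used in [16], following [11]. The construction of transitive groups on leaves from singular elements comes from [12] and [7]. Its measurable form in Section 2.2, with charts supplied by superrigidity for jets, is close to the argument of [21] for analytic actions. The polynomial form of the changes of chart is familiar from the theory of normal forms [9].

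## 2. Regularity of invariant sections

In this section $f_1,\dots,f_r\in D$ are partially hyperbolic, with splittings $E_i\oplus F_i$. Accessibility is not assumed. We call the translates $gW_i$, $g\in D$, the *strong foliations*.

2.1. *Preliminaries.* Let $A=\exp\mathfrak a$ be a maximal $\mathbb R$-split Cartan subgroup of $G$. For a weight $\chi$ we write $\chi(a)$ for $\chi(\log a)$. After passing to a finite cover of $G$, we may assume that every finite dimensional representation of $\mathfrak g$ integrates to $G$. Put $V=\mathbb R^{\dim M}$.

A *$D$-bundle* is a smooth vector bundle over $M$ with a smooth linear lift of the action, on which central elements acting trivially on $M$ act trivially. The letter $\nu$ denotes a typical $D$-ergodic component of $\mu$. We use four standard facts.

(F1) *Strong foliations* [8], [3], [20]. The bundles $E,F$ of a partially hyperbolic $f$ are Hölder. The local leaves of $W$ are $C^\infty$. They vary continuously in the $C^\infty$ topology and Hölder continuously in the $C^0$ topology. The holonomies of $W$ are absolutely continuous, with Jacobians locally bounded above and below.

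If $\Sigma$ is a $C^l$ disc through $x$ complementary to $F(x)$, then for large $n$ the set $f^{-n}\Sigma$ contains a disc of fixed size about $f^{-n}x$. These discs eventually satisfy $C^l$ bounds independent of $\Sigma$ and $x$, and their $C^1$ distance from $W_{\rm loc}(f^{-n}x)$ tends to zero.

(F2) *Density and ergodicity* [24]. A $D$-invariant probability measure on a finite dimensional $G$-module, or on one of its Grassmannians, is carried by the $G$-fixed points. Hence an equivariant measurable map from an ergodic probability $D$-space to such a space is constant. An element of $A$ with nontrivial component in every simple factor is ergodic on every ergodic probability $G$-space.

(F3) *Superrigidity for jets.* Let $\mathcal E$ be a $D$-bundle with fiber $U$. A *chart* is a germ along $\{0\}\times U$ of a vector bundle isomorphism $V\times U\to\mathcal E$. For each $k\ge1$ there exist

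- representations of $G$ on $V$ and $U$, both denoted $\pi$,
- a compact group $K\subset \mathrm{GL}(V)\times\mathrm{GL}(U)$ commuting with $\pi(G)$, and
- a measurable principal $K$-bundle $\mathcal Q$ of $k$-jets of charts over $(M,\nu)$,

such that $g\cdot q=g\circ q\circ\pi(g)^{-1}$ defines an action of $D$ on $\mathcal Q$ which is ergodic for the Haar extension of $\nu$. We write $\sigma(q):V\to T_xM$ for the frame underlying $q$.

This is [6, Ths. 1.3, 1.4], applied to the bounded cocycle with values in the real algebraic group of $k$-jets of chart changes. One conjugates the reductive group $\pi(G)K$ into the linear part and takes $K$ minimal. Those theorems concern algebraically simply connected groups. In general, the central elements of $D$, modulo those acting trivially, act freely almost everywhere, and one applies the theorems on the quotient. The class of $\pi$ is determined by the Lyapunov exponents, so it does not depend on $k$.

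(F4) *The suspension.* If $D$ is a lattice, let $\hat M=(G\times M)/D$, and suspend $\mathcal E,\mu,\nu$ in the same way. All charts and stable manifolds are taken inside the fibers of $\hat M\to G/D$. Identify the fiber over $gD$ with $M$ by $x\mapsto[g,x]$, and let $\hat{\mathcal Q}$ consist there of the jets $q\circ\pi(g)^{-1}$. Then $G$ acts ergodically on $\hat{\mathcal Q}$ by the formula in (F3). If $D=G$, the hats are to be ignored.

For a Dirichlet domain, the word length of the return cocycle is dominated by an integrable function, uniformly for $g$ in a compact set [17], [22, §2]. Pesin theory therefore applies to each $a\in A$. In particular, a $\hat\mu$-conull set contains Lebesgue almost every point of the stable manifold of almost every point ([15]; see [1], [13] for the fibered case).

Let $\exp\xi_i$ be the hyperbolic part of $f_i$, so that $\xi_i$ is conjugate into $\mathfrak a$. By (F3) and recurrence, the Lyapunov spaces of $f_i$ are the images under $\sigma(q)$ of the eigenspaces of $\pi(\xi_i)$, and the exponents are the eigenvalues. By domination, the projection $\Pi_i$ onto $E_i$ along $F_i$ is almost everywhere $\sigma(q)\rho_i\sigma(q)^{-1}$. Here $\rho_i$ is the spectral projection of $\pi(\xi_i)$ onto a sum $V_i$ of its lowest eigenspaces, all with negative eigenvalues. Since $\pi(\xi_i)$ has trace zero on each submodule,
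$$V_i\text{ contains no nonzero }G\text{-submodule.}\tag{1}$$

Let $\mathcal A\subset\mathrm{End}(V)$ be the unital algebra generated by the $\pi(g)\rho_i\pi(g)^{-1}$, $g\in D$. It is normalized by $\pi(G)$ by (F2). Choose an inner product for which $\pi(G)$ is stable under transposition and $\pi(\mathfrak a)$ is symmetric. A $G$-conjugate of each $\rho_i$ is symmetric, so $\mathcal A$ is stable under transposition. It is therefore semisimple.

LEMMA 2.1. *Fix one component $\nu$ and the algebra $\mathcal A$ attached to it. There is a Hölder family of homomorphisms $\Phi_x:\mathcal A\to\mathrm{End}(T_xM)$, $x\in M$, with*
$$\Phi(\pi(g)\rho_i\pi(g)^{-1})=g_*\Pi_i\qquad(g\in D).$$
*It makes every $T_xM$ an $\mathcal A$-module isomorphic to $V$.*

*Proof.* Let $w$ be a noncommutative polynomial in symbols indexed by the pairs $(i,g)$. Substituting the $g_*\Pi_i$ gives a Hölder section $w(\Pi)$. Substituting the matrices attached to a component $\nu'$ gives a matrix $w_{\nu'}$, to which $w(\Pi)$ is conjugate $\nu'$-almost everywhere.

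There are only finitely many classes of representations of $G$ on $V$. So the continuous function $\operatorname{tr}w(\Pi)$ takes finitely many values on a dense set, and is constant. By stability under transposition, $w_{\nu'}=0$ if and only if $\operatorname{tr}(w_{\nu'}w'_{\nu'})=0$ for all $w'$. This condition is independent of $\nu'$, and hence implies $w(\Pi)=0$. Thus $\Phi$ is well defined. Finally, modules over $\mathcal A$ with the same character are isomorphic. □

We call the vectors in the spaces $\pi(g)V_i$, $g\in D$, *strong*. Their span $V_h$ is a $G$-submodule without fixed vectors. It equals $eV$, where $e$ is the unit of the ideal of $\mathcal A$ generated by the conjugates of the $\rho_i$. The *horizontal bundle* $\mathcal H=\Phi(e)TM$ is the span of the tangent bundles of the strong foliations.

A continuous section $s$ of a smooth vector bundle is *horizontally differentiable* if, in local trivializations, there is a continuous field $d_{\mathcal H}s$ of linear maps on $\mathcal H$ which gives the derivative of $s$ along every strong leaf. The rest of this section is devoted to the following result.

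THEOREM 2.2. *Let $s$ be a continuous $D$-invariant section of a $D$-bundle $\mathcal E$. Then $s$ is $C^\infty$ along each strong foliation, with continuous leafwise derivatives, and $s$ is horizontally differentiable. If $s$ is Hölder, so is $d_{\mathcal H}s$.*

We first linearize the action over typical stable manifolds of elements of $A$. In these coordinates $s$ is invariant under a transitive Lie group, and so it is smooth there. We then iterate pieces of these manifolds by $f_i^{-1}$.

2.2. *Transitive groups on stable manifolds.* Remove from $\mathfrak a$ the kernels of the roots, of the nonzero weights of $V$, and of the differences of distinct weights. Let $\mathcal S\subset A$ be a finite Weyl invariant set whose logarithms represent all components of what remains. For $a\in\mathcal S$ put
$$V_a=\bigoplus_{\chi(a)<0}V^\chi .$$
Choose $\lambda>0$ so that all these negative values are less than $-\lambda$.

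Let $\mathcal G_a$ be the group of polynomial vector bundle automorphisms $T$ of $V_a\times U$ for which the coefficients of $\pi(a)^nT^{\pm1}\pi(a)^{-n}$ remain bounded as $n\to+\infty$. The degrees are bounded, so $\mathcal G_a$ is a Lie group. We write $T(v)$ for the induced map of $V_a$. The $\chi$-component of $T(v)$ depends only on the components of $v$ of weights $\chi'$ with $\chi'(a)\ge\chi(a)$.

For $q\in\hat{\mathcal Q}$, let $\varphi_q$ be the representative of $q$ which is polynomial in one of finitely many fixed charts of $\mathcal E$.

LEMMA 2.3. *Let $l$ be large, and let $k$ be large in terms of $l$. For $a\in\mathcal S$ and almost every $q$, the limit*
$$\Psi^a_q=\lim_{n\to\infty}a^{-n}\circ\varphi_{a^n\cdot q}\circ\pi(a)^n$$
*exists in $C^l$ on compact subsets of $V_a\times U$. Off null sets it has the following properties.*

1. *It has the $l$-jet of $q$, restricted to $V_a\times U$. It is a bundle isomorphism covering a diffeomorphism $\psi^a_q$ of $V_a$ onto a stable manifold of $a$.*
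2. *We have $\Psi^a_{q\kappa}=\Psi^a_q\kappa$ for $\kappa\in K$, and $\Psi^a_{g\cdot q}=g\Psi^a_q\pi(g)^{-1}$ whenever $a^nga^{-n}$, $n\geq0$, is bounded. For $w$ normalizing $A$, we have $\Psi^{waw^{-1}}_{w\cdot q}=w\Psi_q^a\pi(w)^{-1}$.*
3. *The maps $\Psi^a_q$ and $\Psi^{a'}_q$ agree over $V_a\cap V_{a'}$.*
4. *If $q$ and $q'$ lie over the same stable manifold, then $(\Psi^a_q)^{-1}\Psi^a_{q'}\in\mathcal G_a$.*

*Proof.* The logarithm of the size of $q$ changes by an integrable amount under $a$. By the ergodic theorem and recurrence, the size of $a^n\cdot q$ is $e^{o(n)}$. By (F4), the $n$th step of the action on the fibers has $C^{k+1}$ norm $e^{o(n)}$, and $a^{-n}$ has $C^{l+1}$ norm at most exponential in $n$, at a rate independent of $k$.

The maps $a\circ\varphi_{a^n\cdot q}$ and $\varphi_{a^{n+1}\cdot q}\circ\pi(a)$ have the same $k$-jet. Consecutive terms of our sequence therefore differ in $C^l$ by at most
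$$e^{o(n)}e^{C_ln}e^{-(k+1-l)\lambda n},$$
with $C_l$ independent of $k$. This is summable for large $k$. The same estimate applied to $a^nga^{-n}$, to $\kappa$ and to $w$ gives (2).

The limit has the stated jet, and $\psi_q^a$ takes values in the stable manifold. Choose a $K$-invariant set of measure greater than $1/2$ on which $\Psi^a_q$ has uniform $C^l$ bounds and is uniformly invertible over a fixed ball, whose image contains a local stable manifold of fixed size. Equivariance and returns to this set give (1).

For (3), both families are $a$-equivariant and have the same $l$-jet on the common subspace. Using returns to a set where both are bounded in $C^l$, we see that their values at a given point differ by $O(e^{Cn-l\lambda n})$, with $C$ independent of $l$. This tends to zero.

For (4), let $T$ be the change of chart. Typical $q,q'$ have infinitely many common return times $n$ to the set chosen above. At these times $\pi(a)^nT\pi(a)^{-n}$ is bounded in $C^l$ over a fixed ball. Hence the $l$th derivatives of $T$ in the base variables are $O(e^{Cn-l\lambda n})$, and $T$ is a polynomial. Conjugation multiplies each coefficient by an exponential in $n$, so boundedness along a subsequence implies boundedness. The same applies to $T^{-1}$. □

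Let $m_a$ be the distribution of $\Psi^a_q$. It is a probability measure on the space of $C^l$ maps $V_a\times U\to\hat{\mathcal E}$. Let $\mathcal N_a\subset\mathcal G_a$ be its stabilizer under precomposition. This is a closed subgroup which contains the image of $K$ and is normalized by $\pi(A)$.

PROPOSITION 2.4. *The group $\mathcal N_a$ is transitive on $V_a$.*

*Proof.* Fix a weight $\chi$ with $\chi(a)<0$. Let $V^{[\chi]}$ be the sum of the weight spaces for positive multiples of $\chi$. Since every simple factor has rank at least two, we can choose $b\in\ker\chi$ with nontrivial component in every factor, and lying in the kernel of no weight independent of $\chi$. There is $a'\in\mathcal S$ with
$$V_{a'}=V^{[\chi]}\oplus V_b,$$
where $V_b$ is the subspace contracted by $\pi(b)$.

For $v\in V_{a'}$, let $\nu_v$ be the distribution of $\psi^{a'}_q(v)$. It is weakly continuous in $v$, and $b_*\nu_v=\nu_{\pi(b)v}$. By (F2) and (F4), for almost all $q$ and $v$ the point $\psi_q^{a'}(v)$ is generic, under both $a'$ and $b$, for some $G$-ergodic component of $\hat\mu$. This component is $\hat\nu$, since the point is $a'$-asymptotic to the base point of $q$.

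Thus, for almost all $v\in V^{[\chi]}$ and $v'\in V_b$, the Cesàro averages of
$$b^n_*\nu_{v+v'}=\nu_{v+\pi(b)^nv'}$$
tend to $\hat\nu$. They also tend to $\nu_v$. By continuity, $\nu_v=\hat\nu$ for every $v\in V^{[\chi]}$.

Now fix $v\in V^\chi$. By Lemma 2.3(3), the point $\psi^a_q(v)$ is typical for almost every $q$. Choosing $q'$ over it, we obtain
$$\tau(q)=(\Psi^a_q)^{-1}\Psi^a_{q'}K\in\mathcal G_a/K,\qquad \tau(b\cdot q)=\pi(b)\tau(q)\pi(b)^{-1}.$$
By recurrence in both time directions, all coefficients not fixed by this conjugation vanish. By ergodicity of $b$, the map $\tau$ is a constant $T_vK$. Here $T_v(0)=v$, and $T_v$ commutes with $\pi(b)$.

The translate of $m_a$ by $T_v$ is then $b$-invariant. It is carried by the maps $\Psi^a_{q'}$, and its base points have distribution $\hat\nu$. Its $K$-average is therefore $m_a$. Since $m_a$ is ergodic for $b$, the translate equals $m_a$. Thus $T_v\in\mathcal N_a$.

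Finally, given $0\ne u\in V_a$, let $v$ be its nonzero weight component with largest value $\chi(a)$. By the triangular form of $\mathcal G_a$, the vector $T_v^{-1}(u)$ has only components with smaller values. After finitely many such steps we reach $0$. □

PROPOSITION 2.5. *Let $s$ be a continuous invariant section of $\mathcal E$, and let $l$ be large. There is a measurable $D$-invariant field $j(x)$ of $1$-jets of sections of $\mathcal E$ with the following property. For each $i$ and $\nu$-almost every $x$, there is a $C^l$ disc through $x$, complementary to $F_i(x)$, on which $s$ is $C^l$ and has at $x$ the $1$-jet induced by $j(x)$.*

*Proof.* By (F2), $s(x)=q(0,s_0)$ for a constant $G$-fixed vector $s_0\in U$. Hence, for each $T\in\mathcal N_a$ and almost every $q$, the point $\Psi^a_qT(0,s_0)$ lies on the graph of $s$. By continuity this holds for all $T$ at once.

By Proposition 2.4, the section $s$ is therefore represented in almost every chart $\Psi_q^a$ by one function $\Theta_a:V_a\to U$, whose graph is the orbit $\mathcal N_a(0,s_0)$. This function is smooth because $T\mapsto T(0)$ is a submersion.

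By Lemma 2.3(3), the derivatives of the $\Theta_a$ at $0$ fit together to a linear map
$$L:\bigoplus_{\chi\ne0}V^\chi\to U.$$
By Lemma 2.3(2), $L$ commutes with $K$ and with the normalizer of $A$. Moreover,
$$L\pi(Y)v=\pi(Y)Lv\qquad(Y\in\mathfrak g_\alpha,\ v\in V^\chi,\ \chi\neq0)\tag{2}$$
whenever the root $\alpha$ is not a negative multiple of $\chi$. Indeed, some $a\in\mathcal S$ then has $\alpha(a)<0$ and $\chi(a)<0$.

We claim that $L$ extends to a $G$-equivariant map. By (2), it sends highest weight vectors to highest weight vectors. It also commutes with the centralizer of $A$. Hence there is a unique $G\times K$-equivariant $L_0:V\to U$ which vanishes on $V^G$ and agrees with $L$ on the highest weight vectors of nonzero weight.

Suppose $L-L_0$ is nonzero on some $V^\chi$, $\chi\neq0$. Take $|\chi|$ maximal and, using the Weyl group, take $\chi$ dominant. The space $V^\chi$ is spanned by highest weight vectors and by the spaces $\pi(\mathfrak g_{-\alpha})V^{\chi+\alpha}$ with $\alpha$ simple. We have $|\chi+\alpha|>|\chi|$. Also, $\chi$ is not proportional to $\alpha$, because $\chi$ is dominant and $\alpha$ has a neighbor in the Dynkin diagram. So (2) and maximality show that $L-L_0$ vanishes on all these spaces. This contradiction proves the claim.

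Let $j(x)$ be the image under $q\in\mathcal Q$ of the $1$-jet of $v\mapsto s_0+L_0v$. It is well defined and invariant. Reading the charts in the fibers of the suspension, or translating them if $D=G$, we obtain the following for almost all $g\in G$ and $x\in M$. There is a $C^l$ disc tangent to $\sigma(q)\pi(g)V_a$ on which $s$ is $C^l$, with $1$-jet induced by $j(x)$.

Choose $a$ in a component whose closure contains a conjugate of $\xi_i$. Then $\pi(g)V_a\supset V_i$ for some $g$. Thus $\pi(g)V_a+\ker\rho_i=V$ for a nonempty open set of $g$, and a subdisc has the required properties. □

2.3. *Uniform estimates.* The discs just obtained have no uniform size, and we have no bounds for the derivatives of $s$ on them. Iteration corrects both defects.

*Proof of Theorem* 2.2. Let $f$ be a high power of $f_i$, and let $\Sigma$ be a disc through $x$ given by Proposition 2.5. Write the discs of (F1) in $f^{-n}\Sigma$ as graphs over balls of a small fixed radius in $E_i(f^{-n}x)$. Let $s_n$ represent $s$ on the $n$th ball in a bounded smooth trivialization. Invariance gives
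$$s_{n+1}=B_n\cdot(s_n\circ\theta_n).$$
For large $n$, the map $\theta_n$ induced by $f$ has derivative of norm at most $2/3$. Both $\theta_n$ and the matrix function $B_n$ have $C^l$ bounds independent of $x$, $\nu$ and $\Sigma$. The bound $b_0$ for $\|B_n\|_{C^0}$ is also independent of $l$. Hence
$$\|d^ls_{n+1}\|\le b_0(2/3)^l\|d^ls_n\|+C_l\|s_n\|_{C^{l-1}}.$$

Take $l$ so large that $b_0(2/3)^l<1/4$. The interpolation inequality
$$\|s_n\|_{C^{l-1}}\le\varepsilon\|d^ls_n\|+C_\varepsilon\|s_n\|_{C^0}$$
gives
$$\|d^ls_{n+1}\|\le\tfrac12\|d^ls_n\|+C'_l\sup_M\|s\|.$$
Thus $\limsup\|s_n\|_{C^l}$ is bounded independently of $x$, $\nu$ and $\Sigma$.

For almost every $x$ there are times $n\to\infty$ with $f^{-n}x\to x$ and $j(f^{-n}x)\to j(x)$. By Arzelà–Ascoli, $s$ satisfies a uniform $C^{l-1}$ bound on the local leaf of $W_i$ through $x$, and its leafwise $1$-jet at $x$ is induced by $j(x)$. As $\nu$ varies, these points are dense. The bound therefore holds on all local leaves. Since $l$ is arbitrary, $s$ is smooth along $W_i$, with continuous derivatives. Invariance gives the same for $gW_i$.

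On a dense set, the derivatives along any given finite collection of strong foliations are restrictions of a single linear map, since $j$ is invariant. Enlarge the collection so that it spans $\mathcal H$. The property then holds everywhere by continuity. This proves horizontal differentiability.

If $s$ is Hölder, its restriction to a local leaf depends Hölder continuously on the base point in $C^0$, and is bounded in $C^2$. By interpolation the dependence is Hölder in $C^1$. □

## 3. Accessible actions of semisimple groups and their lattices

We now assume that $f_1,\dots,f_r$ are jointly accessible. Fix $\nu$, and fix the data of Section 2.2 for $\mathcal E=TM$. Use these data to define $\mathcal A$ and $\Phi$.

3.1. *A horizontal connection.* Let $\mathfrak z$ be the algebra of $\mathcal A$-linear endomorphisms of $V_h$, and $Z$ its group of units. Let $P\subset\mathrm{Hom}(V_h,TM)$ be the principal $Z$-bundle of $\mathcal A$-linear isomorphisms $V_h\to\mathcal H_x$. The group $D$ acts on $P$ by
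$$g\cdot p=dg\circ p\circ\pi(g)^{-1}.$$

Theorem 2.2 applies to $\Phi$, which is an invariant section of $\mathrm{Hom}(\mathcal A,\mathrm{End}\,TM)$. Let $\sum c_k\otimes c'_k$ be a separability idempotent of $\mathcal A$. If a smooth frame $B(x)$ is $\mathcal A$-linear at $x_0$, then $\sum\Phi_x(c_k)B(x)c_k'$ is $\mathcal A$-linear for all $x$ and equals $B$ at $x_0$. Thus $P$ has local sections with all the regularity in Theorem 2.2.

A *horizontal connection* is a covariant derivative $\nabla_XY$, for $X\in\mathcal H$ and horizontally differentiable sections $Y$ of $\mathcal H$, which commutes with $\Phi(\mathcal A)$.

LEMMA 3.1. *There is a $D$-invariant horizontal connection with Hölder coefficients.*

*Proof.* Local sections of $P$ give local horizontal connections. Two of them differ, in a frame, by an element of $V_h^*\otimes\mathfrak z$. The bracket $[X,Y]=d_{\mathcal H}Y(X)-d_{\mathcal H}X(Y)$ is independent of coordinates and natural under $D$. Define the torsion to be
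$$\Phi(e)(\nabla_XY-\nabla_YX-[X,Y]).$$
A change of connection changes the torsion through the skew-symmetrization map
$$\partial:V_h^*\otimes\mathfrak z\to\textstyle\bigwedge^2V_h^*\otimes V_h.$$

We show that $\partial$ is injective. An element of its kernel is a symmetric bilinear map $\beta$ which is $\mathcal A$-linear in each variable. For $c,c'\in\mathcal A$,
$$cc'\beta(v,w)=\beta(cv,c'w)=c'c\beta(v,w).$$
So $\beta$ takes values in the sum $V'$ of the isotypic components of $V_h$ on which $\mathcal A$ acts commutatively. The connected group $G$ fixes the center of $\mathcal A$ pointwise. Hence $V'$ is a $G$-submodule on which each $\rho_i$ commutes with $\pi(G)$. By (1), $\rho_iV'=0$ for all $i$. Therefore $V'=eV'=0$.

The orthogonal complement of the image of $\partial$ is invariant under $Z$ and $\pi(G)$, because these groups are stable under transposition. There is a unique horizontal connection with torsion in this complement. By uniqueness it is globally defined and $D$-invariant. Its coefficients are smooth functions of the base point, $\Phi$ and $d_{\mathcal H}\Phi$. □

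Denote this connection by $\nabla$.

LEMMA 3.2. *For $u\in C^\infty(M)$, all iterated horizontal derivatives $\nabla^lu$ exist. They are Hölder, and smooth along strong leaves with continuous leafwise derivatives.*

*Proof.* Extend tensors on $\mathcal H$ to $TM$ by $\Phi(e)$. We show by induction that $\nabla^lu=s_l(j^lu)$, where $j^lu$ is the $l$-jet of $u$ and $s_l$ is a Hölder invariant section of the $D$-bundle
$$\mathrm{Hom}\big(J^l(M,\mathbb R),(T^*M)^{\otimes l}\big).$$
This is clear for $l=1$. Given $s_l$, Theorem 2.2 shows that it is smooth along strong leaves and has a Hölder horizontal derivative. So $\nabla^{l+1}u$ exists and has the same form. Invariance of $s_{l+1}$ follows from that of $\nabla$. □

The identity $(\nabla_XY)u=XYu-\nabla^2u(X,Y)$ shows that $\nabla$ is uniformly smooth along each strong foliation. It preserves the tangent bundle of the foliation, which is the image of a parallel projection.

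For a strong vector $v$, let $R_v^t$ be the flow on $P$ which transports $p$ along the leafwise geodesic with initial velocity $pv$. This flow is continuous. It is complete, since a conjugate of some $f_i$ contracts the initial velocity, and geodesics with short initial velocity exist for unit time.

Let $\mathcal O_0$ be the algebra of smooth functions of finitely many of the functions
$$p\mapsto\nabla^lu(pw_1,\dots,pw_l),\qquad u\in C^\infty(M),\ l\geq0,\ w_j\in V_h.$$
Its elements are locally Hölder on $P$. The derivative of the displayed function along $R^t_v$ is $\nabla^{l+1}u(pv,pw_1,\dots,pw_l)$. This is linear in $v$. We therefore obtain derivations $X_w$ of $\mathcal O_0$, depending linearly on $w\in V_h$.

Fix a basis of $V_h$ consisting of strong vectors. For compact $C\subset P$, let $\|u\|_{l,C}$ be the supremum on $C$ of all iterated derivatives of order at most $l$ along the corresponding flows. Let $\mathcal O$ be the completion of $\mathcal O_0$ for these seminorms, regarded as a space of functions on $P$. It is closed under composition with smooth functions. The $X_w$ act continuously on it, and for strong $v$ the operator $X_v$ is still differentiation along $R^t_v$. Let $\mathfrak L$ be the Lie algebra of operators generated by the $X_w$.

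3.2. *Smoothness of broken geodesics.* So far nothing is known about the differentiability of one flow along the orbits of another. We obtain it from the contraction.

LEMMA 3.3. *For strong $v$, the operator $\operatorname{ad}X_v$ is locally nilpotent on $\mathfrak L$.*

*Proof.* Since $\operatorname{ad}X_v$ is a derivation, it suffices to show that $Y=(\operatorname{ad}X_v)^mX_w$ vanishes for large $m$. Let $u\in C^\infty(M)$. By the chain rule, $Yu(p)$ and $YX_{w'}u(p)$ depend only on the $2$-jet of $u$. They are continuous tensors in $pv,pw,pw'$. Hence, uniformly on $P$,
$$|Yu(p)|\le c_m|pv|^m|pw|\,\|u\|_{C^2},\qquad |YX_{w'}u(p)|\le c_m|pv|^m|pw||pw'|\,\|u\|_{C^2}.$$

Let $f$ be a conjugate of some $f_i$ whose strong stable bundle contains $pv$. The left sides do not change if we apply $df^n$ to the vectors and replace $u$ by $u\circ f^{-n}$. The right sides become $O(e^{Cn-m\delta n})$, with $C,\delta>0$ independent of $m$. So for large $m$ the operator $Y$ annihilates all the functions $u$ and $X_{w'}u$. Finitely many of these embed $\mathrm{Hom}(V_h,TM)$ in a Euclidean space.

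Regard $Y$ as a homogeneous Lie polynomial of degree $d=m+1$ in the basis fields. In the free nilpotent group of step $N$, write $\exp Y$ as a finite product of exponentials of multiples of the generators. Scale these multiples by $t$ and follow the corresponding flows from $p$, reaching a point $p_t$. Successive applications of Taylor's formula give, for $\phi\in\mathcal O_0$,
$$\phi(p_t)=\sum_{dk\le N}\frac{t^{dk}}{k!}Y^k\phi(p)+O(t^{N+1}).$$
Applied to the embedding functions, this gives $\operatorname{dist}(p_t,p)=O(t^{N+1})$. Any given $\phi\in\mathcal O_0$ is Hölder near $p$, so $\phi(p_t)-\phi(p)=o(t^d)$ if $N$ is large. Hence $Y\phi(p)=0$. By continuity, $Y=0$ on $\mathcal O$. □

PROPOSITION 3.4. *For strong $v$ and $u\in\mathcal O$, the function $u\circ R_v^t$ belongs to $\mathcal O$ and depends continuously on $t$. For $Y\in\mathfrak L$,*
$$(e^{t\operatorname{ad}X_v}Y)(u\circ R^t_v)=(Yu)\circ R^t_v.\tag{3}$$

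*Proof.* First let $u\in C^\infty(M)$, and choose $f$ as in the last proof. Fix a smooth embedding $I:M\to\mathbb R^d$. Using a tubular neighborhood, extend $u\circ f^{-n}$ to a function $\tilde u_n$ on $\mathbb R^d$ whose $C^l$ norm is at most exponential in $n$ for each $l$. For a given $N$, put
$$u_n=\tilde u_n\Big(\sum_{k<N}\frac{t^k}{k!}X_v^k(I\circ f^n)\Big)\in\mathcal O_0.$$

The $k$th term of the sum is $t^k\nabla^kI(\zeta_n,\dots,\zeta_n)/k!$, where $\zeta_n=df^n(pv)=O(e^{-\delta n})$. So the sum is the Taylor polynomial of the geodesic with initial velocity $\zeta_n$. For $p$ and $t$ in compact sets it follows that
$$|u_n-u\circ R^t_v|\le c_Ne^{(C_0-N\delta)n}.$$
Applying $X_w$ to a term of the sum raises the order of $\nabla^kI$ by one and inserts the argument $df^n(pw)$. Therefore
$$\|u_n\|_{l,C}\le c_{N,l,C}\,e^{C_ln}.$$
The rates $C_0$ and $C_l$ do not depend on $N$.

Repeated use of the interpolation inequality along single flow lines gives
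$$\|\phi\|_{l,C}\le c\,\|\phi\|_{0,C'}^{2^{-l}}\|\phi\|_{l+1,C'}^{1-2^{-l}}$$
for a larger compact set $C'$. Apply this to $u_{n+1}-u_n$. For any $l$, a large enough $N$ makes $u_n$ converge in the seminorms of order $l$, locally uniformly in $t$. Thus $t\mapsto u\circ R^t_v$ is a continuous path in $\mathcal O$.

Now let $u\in\mathcal O$ be any function with this last property. The path $w_t=u\circ R^t_v$ is differentiable in $\mathcal O$, with derivative $X_vw_t$. Put $Y_t=e^{t\operatorname{ad}X_v}Y$, which is a polynomial in $t$ by Lemma 3.3. Then
$$\frac{d}{dt}\big((Y_tw_t)\circ R_v^{-t}\big)=\big([X_v,Y_t]w_t+Y_tX_vw_t-X_vY_tw_t\big)\circ R_v^{-t}=0.$$
This proves (3) for $u$. It also shows that $Yu$ has the same property.

The property is preserved by composition with smooth functions, so it holds on all of $\mathcal O_0$. By (3), the operators $u\mapsto u\circ R^t_v$ are continuous for our seminorms, locally uniformly in $t$. The assertions therefore extend to $\mathcal O$. □

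PROPOSITION 3.5. *The bundle $P$, the vector fields $X_w$ and the strong foliations are $C^\infty$.*

*Proof.* For strong vectors $v_1,\dots,v_k$ and $p_0\in P$, consider
$$\gamma(t)=R^{t_k}_{v_k}\cdots R^{t_1}_{v_1}p_0.$$
By (3), for $u\in\mathcal O$ we have $\partial_j(u\circ\gamma)=(Y_j(t)u)\circ\gamma$, where $Y_j(t)$ is a polynomial with values in $\mathfrak L$. By induction, $u\circ\gamma$ is $C^\infty$.

Let $\Omega$ be the open set of points near which $P$ has a section $p$ such that $u\circ p$ is smooth for every $u\in\mathcal O$. Fix bases of $V_1,\dots,V_r$. Over a leaf of $W_i$, the fields given by the basis of $V_i$ span the horizontal distribution of a smooth connection. By the orbit theorem [23], their flows lead from any frame over the leaf to a frame over any other point of the leaf.

By accessibility, the projections of countably many maps $\gamma$ therefore cover $M$. By Sard's theorem one of these projections is a submersion somewhere. A local right inverse shows that $\Omega\neq\emptyset$.

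Let $y\in\Omega$, with section $p$, and let $z\in W_i(y)$. Choose a composition $R$ of flows along $W_i$ taking $p(y)$ to a frame over $z$. Let $v_1,\dots,v_d$ be the basis of $V_i$, and put
$$\gamma(y',t)=R^{t_d}_{v_d}\cdots R^{t_1}_{v_1}R\,p(y').$$
As above, $u\circ\gamma$ is smooth for all $u\in\mathcal O$. The projection $\bar\gamma$ to $M$ keeps $y'$ in its leaf, and its $t$-derivative at $(y,0)$ maps isomorphically onto $E_i(z)$.

By the implicit function theorem, the holonomy from a transversal at $y$ to a transversal at $z$ is smooth. Its Jacobian is bounded below by (F1). Hence $\bar\gamma$ is a submersion at $(y,0)$, and $z\in\Omega$. Accessibility gives $\Omega=M$.

The functions $X_wu$, $u\in C^\infty(M)$, are the coordinates of a frame. So our sections are smooth, and with them $P$ and the bundles $p\,\pi(g)V_i$. Smoothness of the functions $X_wX_{w'}u$ along these sections gives smoothness of $\nabla$, and hence of the $X_w$. □

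3.3. *The homogeneous structure.* Let $\nu_P$ be the image of the measure on $\mathcal Q$ under $q\mapsto\sigma(q)|_{V_h}$. It is a $D$-invariant ergodic probability measure on $P$. From now on $K$ denotes the image of our compact group in $Z$. The measure $\nu_P$ is $K$-invariant, and is carried by a Borel set $B$ which meets each fiber in at most one $K$-orbit.

For $S\in\mathfrak z$, let $S^\dagger$ be the corresponding vertical vector field. Let $\mathfrak m$ be the space of pairs $(w,S)\in V_h\oplus\mathfrak z$ such that
$$\int(X_w+S^\dagger)\phi\,d\nu_P=0\qquad\text{for all }\phi\in C_c^\infty(P).$$
Equivalently, the local flow of $X_w+S^\dagger$ preserves $\nu_P$. The space $\mathfrak m$ contains the Lie algebra $\mathfrak k$ of $K$. It is invariant under $K$ and $D$, and hence under $G$, which acts on $\mathfrak z$ by conjugation.

LEMMA 3.6. *The projection $\mathfrak m\to V_h$ is onto.*

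*Proof.* By (F2), $\sigma(q)=q(0,\iota\,\cdot)$ for a constant isomorphism $\iota:V\to U$. Thus the chart $\Psi=\Psi^a_q$ determines the full frame $\sigma(\Psi)=\Psi(0,\iota\,\cdot)$.

Let $v\in V_h$ have weight $\chi$, with $\chi(a)<0$. By Proposition 2.4 there is an element $Y$ of weight $\chi$ in the Lie algebra of $\mathcal N_a$ which moves $0$ with velocity $v$. The flow $\Psi_t=\Psi\circ\exp tY$ preserves $m_a$ and commutes with $\ker\chi\subset A$.

Suppose $D$ is a lattice, and work in the fiber over $gD$. For almost every $\Psi$, the frames
$$p_t=\sigma(\Psi_t)\pi(g)|_{V_h}$$
form a $C^1$ curve in $P$ whose projection has velocity $p_t\pi(g)^{-1}v$. The velocity of the curve is therefore
$$X_{\pi(g)^{-1}v}+\big(\pi(g)^{-1}S(\Psi_t)\pi(g)\big)^\dagger$$
for some $S(\Psi_t)\in\mathfrak z$. Invariance of $\nabla$ shows that $S$ does not depend on the representative $g$.

For $b\in\ker\chi$ we have $S(b\cdot\Psi)=\pi(b)S(\Psi)\pi(b)^{-1}$. By recurrence and ergodicity, $S$ is constant. For almost every $g$, each $p_t$ has distribution $\nu_P$, so the displayed field belongs to $\mathfrak m$. If $D=G$, the same argument applies with $g=1$.

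The image of $\mathfrak m$ is thus a submodule containing $V_h\cap V_a$. This subspace generates $V_h$, since $V_h$ has no fixed vectors. □

PROPOSITION 3.7. *We have $\nu=\mu$, and the support of $\nu_P$ is a smooth principal $K$-subbundle $P_0$ of $P$.*

*Proof.* Choose a $G$-equivariant linear section $w\mapsto(w,S(w))$ of $\mathfrak m\to V_h$, and put $X'_w=X_w+S(w)^\dagger$. Let $O$ be the orbit of a point $p$ under the local flows of the $X'_v$, with $v$ in the fixed bases of $V_1,\dots,V_r$. It is an immersed submanifold [23].

We first show that $O$ projects onto $M$. Let $c$ be a smooth path in a leaf of $W_i$, and let $p(t)$ be a parallel frame along it. Put $w(t)=p(t)^{-1}\dot c(t)\in V_i$. The lift $p(t)z(t)$ is tangent to the span of the $X'_v$, $v\in V_i$, provided that
$$\dot z=z\,S(z^{-1}w),\qquad z(0)=1.$$
Grade $V_h$ and $\mathfrak z$ by the eigenvalues of $\xi_i$. The space $V_i$ has negative degrees, and $S$ preserves degrees. We may therefore solve with $z=1+\sum_{\omega<0}z_\omega$. The equation for $z_\omega$ involves only the $z_{\omega'}$ with $\omega<\omega'<0$, so the solution exists along all of $c$. Accessibility now shows that $O\to M$ is onto.

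The rank of $O\to M$ is constant. Indeed, the image of the tangent space of $O$ contains each $E_i$, and the flows along $W_i$ transport this image modulo $E_i$ by the linear holonomy of $W_i$. By Sard's theorem, $O\to M$ is a submersion.

The flows preserve $\nu_P$. By Fubini's theorem we can choose $p$ so that every finite composition of them takes $p$ into $B$ for almost all values of the times. By the orbit theorem, each point of $O$ is the image of a regular point of such a composition, regarded as a function of the times. So Lebesgue almost every point of $O$ lies in $B$.

It follows that almost every fiber of $O$ lies in a single $K$-orbit. By continuity, all local sections of $O\to M$ agree modulo $K$. Hence $P_0=OK$ is a smooth principal $K$-bundle, which coincides with $B$ over a set of full volume.

We could have restricted $B$ to lie over any given $\nu$-conull set. Thus $\mu\ll\nu$, and $\mu=\nu$ by ergodicity of $\nu$. Consequently $\nu_P$ is the Haar extension of $\mu$ to $P_0$. □

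*Proof of Theorem* 1.3. The compact manifold $P_0$ is $D$-invariant, and the fields of $\mathfrak m$ are tangent to it. Let $\mathfrak h$ be the Lie algebra which they generate on $P_0$.

For each $d$, consider the finite dimensional $G$-module of Lie polynomials of degree at most $d$ in $\mathfrak m$. The kernel of evaluation at $p\in P_0$ depends equivariantly on $p$. By (F2) it is almost everywhere a constant submodule, and its elements then vanish identically on $P_0$. Therefore $\mathfrak h\to T_pP_0$ is injective for almost every $p$. So $\mathfrak h$ is finite dimensional, and it is a $G$-module.

Let $H$ be the simply connected group whose action on $P_0$ is generated by $\mathfrak h$. The algebra $\mathfrak h$ is normalized by $K$ and contains $\mathfrak k$, and $O\to M$ is a surjective submersion. Hence all $H$-orbits are open. They are the finitely many components of $P_0$, and $K$ permutes them transitively. Each is of the form $H/\Lambda$ with $\Lambda$ discrete and cocompact.

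Fix one component, and replace $K$ by its stabilizer. Then $M=K\backslash H/\Lambda$. The actions of $D$ and of the original $K$ on $P_0$ commute and normalize $\mathfrak h$. Composing an element of $D$ with a suitable element of the original $K$ gives an affine map of $H/\Lambda$ which normalizes the stabilizer. The subgroup of $D$ preserving the component has finite index.

If $D=G$, express the generators of the action in the framing $\mathfrak h$. This gives an equivariant map $P_0\to\mathrm{Hom}(\mathfrak g,\mathfrak h)$, which is constant by (F2). So $G$ acts by left translations. □

3.4. *Weakly hyperbolic and Anosov actions.* It remains to check accessibility in the situations of the two corollaries.

*Proof of Corollary* 1.4. In the first case, apply Theorem 1.3 to $f$ and $f^{-1}$.

In the second case, choose continuous vector fields, each tangent to some $W_i$ and uniformly smooth along it, which form a basis at a given point $x$. The composition of their flows, applied to $x$, is continuous in the times. It is differentiable at $0$, with invertible derivative. By degree theory its image contains a neighborhood of $x$. Thus every accessibility class is open, and there is only one. □

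*Proof of Corollary* 1.5. The Lie algebra of the stabilizer varies continuously. By (F2) it is an ideal almost everywhere, and so it is a constant ideal. Hence the action is locally free, and we have an exact sequence of $G$-bundles
$$0\to M\times\mathfrak g\to TM\to N\to0.$$

Let $g$ be hyperbolic on $N$. By the cone criterion, so is $bg^m$ for all large $m$ and all $b$ in a fixed neighborhood of the identity. Choose $m$ so that the elliptic part of $\mathrm{Ad}(g^m)$ is close to the identity. The remaining part lies in a triangular Iwasawa subgroup. We can therefore choose $b$ so that $f=bg^m$ has regular hyperbolic part.

For $\theta<1$ close to $1$, the map $\theta^{-1}df$ is hyperbolic on both $M\times\mathfrak g$ and $N$. Hyperbolicity means that the induced operator on continuous sections has no spectrum on the unit circle [19], and this property passes to extensions. Thus $f$ is partially hyperbolic. Its bundle $E$ projects onto the stable bundle of $N$, and contains the subspace of $\mathfrak g$ contracted by $\mathrm{Ad}(f)$.

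Apply Lemma 2.1 to $f$. The conjugates of the contracted subspace span $\mathfrak g$, so $\mathcal H$ contains the orbit directions. Hence $f$ uniformly expands $TM/\mathcal H$. But the exponents on this quotient come from the $G$-module $V/V_h$, and their sum is zero. Thus $\mathcal H=TM$, and Corollary 1.4(2) applies to finitely many conjugates of $f$.

Suppose finally that the action is trellised. Then $TM$ is spanned by the $A$-orbit directions and by continuous $A$-invariant line fields. Each line field gives an $A$-equivariant map $P_0\to\mathbb P(\mathfrak h/\mathfrak k)$. This map is constant by recurrence and (F2), so $K$ preserves the corresponding line. The group $K$ also fixes the $A$-directions. Its faithful representation on $\mathfrak h/\mathfrak k$ is therefore diagonalizable over $\mathbb R$, and $K$ is finite. □
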